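\documentclass[11pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\df}{def}

\numberwithin{equation}{section}
\begin{document}
\title[Convergents without Spurious Poles]
{Convergents without spurious poles in the continued fraction
expansions of some analytic functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F(z)$ be holomorphic at the origin and let $\pi_{m}$ denote its $m$-th
diagonal Pad\'e approximant. We prove the Baker--Gammel--Wills conjecture for
every $F$ which is meromorphic in the plane and whose Nevanlinna characteristic
satisfies
\begin{equation*}
\liminf_{r\to\infty}\frac{\log\log T(r,F)}{\log r}<2.
\end{equation*}
That is, a subsequence of the $\pi_{m}$ converges to $F$ locally uniformly away
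from the poles of $F$.

The same holds in any domain of meromorphy, provided that the best rational
approximations of degree $n$ on some disc about the origin have error
$O((\log n)^{-\kappa n})$ with $\kappa>1$.

We also show that, for an arbitrary convergent power series and all large $N$,
some $\pi_{m}$ with $m\leq N$ is a uniformly good approximation on the disc
$|z|\leq(\log N)^{-1/2-\epsilon}$.
\end{abstract}

\maketitle

\section{Introduction}\label{S:intro}
The diagonal Pad\'e approximants $\pi_{m}$ of a power series $F(z)$ are the
convergents of the continued fraction of $F(1/t)$, whose partial quotients are
polynomials in $t$. They have been used for analytic continuation since the
nineteenth century, but their convergence is well understood only for special
classes of functions. The obstacle is that $\pi_{m}$ may have \emph{spurious}
poles, at points where $F$ is holomorphic. Wallin \cite{W74} found an entire
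function for which the sequence $\pi_{m}(z)$ diverges at every $z\neq0$.

In \cite{BGW61}, Baker, Gammel and Wills conjectured that this obstacle can be
avoided by passing to a subsequence. In its usual form, their conjecture says
that if $F$ is meromorphic in a disc about the origin, then some subsequence of
the $\pi_{m}$ converges to $F$ uniformly on each compact subset of the disc
which omits the poles of $F$.

Lubinsky \cite{L03} disproved this for a disc of finite radius, using the
Rogers--Ramanujan continued fraction, and Buslaev \cite{B02} gave an algebraic
counterexample which is holomorphic in the disc. These examples left open the
case of entire functions and of functions meromorphic in the whole plane. This
and other surviving forms of the conjecture are discussed in \cite{S97} and
\cite{L14}.

For functions meromorphic in the plane, weaker kinds of convergence are
classical. Nuttall \cite{N70} proved convergence in measure and Pommerenke
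\cite{P73} proved convergence in capacity. Gonchar \cite{G72} studied the larger
class of functions whose best rational approximations converge faster than
geometrically. In \cite{E75}, Edrei proved convergence almost everywhere when
$F$ has finitely many essential singularities whose orders have sum less than
two. For an arbitrary convergent series, Lubinsky \cite{L95} showed that, along
a subsequence, the origin attracts only a vanishing proportion of the poles.

Much less has been published about uniform convergence. The closest result we
know of is in \cite{L85}, where Lubinsky proved the conjecture for entire
functions $\sum c_{j}z^{j}$ satisfying an explicit condition on the
coefficients, which holds if
\begin{equation}\label{lub}
\limsup_{j\to\infty}|c_{j}|^{1/j^{2}}<\frac{1}{3}.
\end{equation}
Functions satisfying \eqref{lub} have order zero. In \cite{L19} he obtained
uniformly convergent subsequences for all entire functions, but for multipoint
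approximants whose interpolation points are suitably chosen.

In this paper we prove the conjecture for every meromorphic function such that
$T(r,F)\leq\exp(r^{\alpha})$ for some $\alpha<2$ and arbitrarily large $r$
(Theorem \ref{t1}). This covers all functions of finite order, and also
functions such as $\exp(e^{z})$. No regularity of the coefficients is needed.
We then prove the conjecture in arbitrary domains for functions with
sufficiently good rational approximations (Theorem \ref{t2}), and prove a
version on slowly shrinking discs for every convergent series (Theorem
\ref{t3}). We do not settle the case of unrestricted growth.

All three theorems follow from Proposition \ref{prop1}. For each value of $t$
the continued fraction specializes to a path in hyperbolic space, and we look
for one place at which this path is nearly straight for all $t$ on a contour.
If the degree is $n$, there are about $\log n$ scales to be controlled, and each
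contributes an exceptional set of values of $t$. Under our hypotheses the direct
estimates show that these sets have small total \emph{area}, but not that they
have small total \emph{length}, which is what is needed to find a contour. The
main step is to deduce from the area estimate that the polynomials responsible
have very few zeros in the relevant region. A second pass through the argument
then gives the length estimate.

Some of the ingredients are familiar from other settings. Our selection of good
places on the path is in the spirit of Karlsson and Margulis \cite{KM99}, and
the combination of Cartan's estimate with a local-to-global principle for matrix
products is in the spirit of Goldstein and Schlag \cite{GS01}.

\section{Some Preliminary Lemmas}\label{S:prelim}

Notation: We work with the variable $t=1/z$. The closed unit disc is denoted by
$\Delta$, normalized area on $\Delta$ by $\nu$, and $\int_{\Delta}v\,d\nu$ by
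$\langle v\rangle$. For a polynomial $P$ we put $\|P\|=\max_{\Delta}|P|$.
Vectors carry the Euclidean norm and matrices the operator norm. For
$\alpha=1,2$, we let $h_{\alpha}(Z)$ be the infimum of $\sum r_{i}^{\alpha}$
over all coverings of $Z$ by discs of radii $r_{i}$. Thus
$\nu(Z)\leq h_{2}(Z)$, and $h_{2}(Z)\leq h_{1}(Z)$ if $h_{1}(Z)<1$. In this
section $C$ denotes an absolute constant, unless otherwise stated.

We begin with the form of Cartan's estimate that we need.

\begin{lemma}\label{l:cartan}
Let $v\not\equiv-\infty$ be subharmonic in $\mathbb{C}$, with Riesz measure
$\mu$, and suppose that $v(t)\leq m\log|t|+O(1)$ as $t\to\infty$. Let $y\geq0$.
\begin{itemize}
\item[(i)] $v\leq\langle v\rangle+Cm$ on $\Delta$, and
$\langle|v-\langle v\rangle|\rangle\leq Cm$.
\item[(ii)] For $\alpha=1,2$,
\[
h_{\alpha}\{t\in\Delta:v(t)<\langle v\rangle-my\}\leq Ce^{-\alpha y}.
\]
\item[(iii)] If $E\subset\Delta$ and the $\rho$-neighborhood of $E$ has
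$\mu$-measure at most $m'$, then, with $C_{\rho}$ depending only on $\rho$,
\[
h_{1}\{t\in E:v(t)<\langle v\rangle-C_{\rho}m-m'y\}\leq Ce^{-y}.
\]
\end{itemize}
\end{lemma}

\begin{proof}
The measure $\mu$ has mass at most $m$ and, for some constant $v_{0}$,
\[
v(t)=v_{0}+\int_{|a|\leq2}\log|t-a|\,d\mu(a)
+\int_{|a|>2}\log|1-t/a|\,d\mu(a).
\]
Hence $v\leq v_{0}+Cm$ on $\Delta$ and $\langle v\rangle\geq v_{0}-Cm$, which
gives (i).

Let $\mu'$ be a compactly supported measure of mass at most $m'$, and let
$0<H\leq1$. If $\mu'(B(t,r))\leq m'(r/H)^{\alpha}$ for all $r>0$, then
\[
\int\log|t-a|\,d\mu'(a)\geq-\int_{0}^{1}\mu'(B(t,r))\frac{dr}{r}
\geq m'(\log H-1).
\]
By Vitali's covering lemma, the remaining points $t$ form a set with
$h_{\alpha}\leq(5H)^{\alpha}$. For (ii), apply this to the restriction of $\mu$
to $|a|\leq2$. For (iii), restrict further to the $\rho$-neighborhood of $E$,
and note that the rest of $\mu$ contributes at least $-C_{\rho}m$ on $E$.
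\end{proof}

For the rest of this section and the next, $U$ is an open subset of the Riemann
sphere whose complement $U^{c}$ is non-empty and lies in $|t|\leq1/4$, and $f$
is holomorphic in $U$ with $f(\infty)=0$. Write
\[
f=[0;A_{1},A_{2},\dots],\qquad A_{k}\in\mathbb{C}[t],\quad\deg A_{k}\geq1,
\]
let $P_{k}/Q_{k}$ be the convergents, and put $R_{k}=Q_{k}f-P_{k}$. As usual,
$Q_{0}=P_{-1}=1$ and $P_{0}=Q_{-1}=0$. Then $P_{k}/Q_{k}$ is the Pad\'e
approximant $\pi_{m}$ with $m=\deg Q_{k}$, and
\begin{equation}\label{det}
Q_{k}R_{k-1}-Q_{k-1}R_{k}=\pm1,\qquad
R_{k}=O(t^{-\deg Q_{k+1}})\quad(t\to\infty).
\end{equation}
If the expansion ends with $A_{k}$, then $R_{k}=0$. We fix a positive integer
$n$ and let $\ell$ be the largest index with $\deg Q_{\ell}\leq n$.

The next lemma is the standard estimate behind the results in \cite{N70} and
\cite{P73}.

\begin{lemma}\label{l:np}
Let $P^{*}$, $Q^{*}$ be polynomials such that $\deg Q^{*}\leq n$ and
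$|Q^{*}f-P^{*}|\leq\omega$ on $U\cap\Delta$. Let $E'$ be a compact subset of
$U\cap\{|t|<1\}$. Then $|Q^{*}R_{\ell}|\leq C\omega\|Q_{\ell}\|$ on $E'$, where
$C$ depends only on $U$ and $E'$.
\end{lemma}

\begin{proof}
The function $Q^{*}R_{\ell}$ is holomorphic in $U$, vanishes at $\infty$, and
differs from $Q_{\ell}(Q^{*}f-P^{*})$ by a polynomial. Apply Cauchy's formula on
a cycle in $(U\cap\Delta)\setminus E'$ which winds once around $U^{c}$ and does
not wind around any point of $E'$. The polynomial contributes nothing.
\end{proof}

We now turn the first $\ell$ partial quotients into a path. Let
$D=\operatorname{diag}(e,e^{-1})$, and let $m_{k}$ be the least non-negative
integer with $\|A_{k}\|\leq e^{2m_{k}}$. Then
\[
\begin{pmatrix}A_{k}&1\\1&0\end{pmatrix}=D^{m_{k}}V_{k}D^{m_{k}},
\qquad\text{where }
V_{k}=\begin{pmatrix}e^{-2m_{k}}A_{k}&1\\1&0\end{pmatrix}.
\]
Let $M_{1},M_{2},\dots$ be the successive letters of the infinite word
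\[
D^{m_{1}}\,V_{1}\,D^{m_{1}+m_{2}}\,V_{2}\cdots
D^{m_{\ell-1}+m_{\ell}}\,V_{\ell}\,D\,D\,D\cdots.
\]
Each letter has determinant $\pm1$, and norm at most $e$ on $\Delta$. For
$0\leq a\leq b$, put $W(a,b)=M_{a+1}\cdots M_{b}$, and let $\deg(a,b)$ be the
sum of the degrees of these letters. Thus $\deg(a,b)\leq n$, and $\deg(a,b)=0$
only if all the letters are $D$. For each $a$ there are integers $k\leq\ell$ and
$s$ such that
\begin{equation}\label{Wform}
W(0,a)=\begin{pmatrix}Q_{k}&Q_{k-1}\\P_{k}&P_{k-1}\end{pmatrix}D^{s}.
\end{equation}

Let $\mathbb{H}$ be the space of cosets $g\,\mathrm{U}(2)$, where $g$ is a
complex $2\times2$ matrix with $|\det g|=1$, and let the distance between the
cosets of $g$ and $g'$ be $\log\|g^{-1}g'\|$. Up to scale this is hyperbolic
$3$-space. The Gromov product is
\[
(a|b)_{p}=\tfrac12\big(\dist(p,a)+\dist(p,b)-\dist(a,b)\big).
\]
We use the following standard facts (see \cite{BH99}, Chapters II.2 and III.H),
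in which $\delta>0$ is an absolute constant.
\begin{itemize}
\item[(H1)] $(a|c)_{p}\geq\min\{(a|b)_{p},(b|c)_{p}\}-\delta$.
\item[(H2)] If $0\leq u\leq(b|c)_{a}$, then the points of the geodesics $[a,b]$
and $[a,c]$ at distance $u$ from $a$ are within $\delta$ of each other.
\item[(H3)] The distance between two points, each moving along a geodesic at
constant speed, is a convex function of time.
\end{itemize}

For $t\in\mathbb{C}$, let $o_{t}(a)\in\mathbb{H}$ be the coset of $W(0,a)(t)$,
and put
\[
d_{t}(a,b)=\dist(o_{t}(a),o_{t}(b)),\qquad d(a,b)=\langle d_{t}(a,b)\rangle.
\]
Both are pseudometrics on the indices. For $a\leq b$ we have
$d_{t}(a,b)=\log\|W(a,b)(t)\|$, so Lemma \ref{l:cartan} applies to this
function of $t$ with $m=\deg(a,b)$. We write $(a|b)_{p,t}$ and $(a|b)_{p}$ for
the Gromov products formed from $d_{t}$ and $d$. For $0\leq\theta\leq1$, let
$\xi_{t}(a,b,\theta)$ be the point of the geodesic $[o_{t}(a),o_{t}(b)]$ at
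distance $\theta d_{t}(a,b)$ from $o_{t}(a)$.

It is convenient to allow the index $\infty$. Put
\[
\mathbf{v}_{a}=W(0,a)^{-1}\begin{pmatrix}Q_{\ell}\\P_{\ell}\end{pmatrix},
\qquad d_{t}(a,\infty)=\log|\mathbf{v}_{a}(t)|.
\]
The polynomial vector $\mathbf{v}_{a}$ never vanishes and has degree at most
$\deg(a,\infty)\leq n$, so Lemma \ref{l:cartan} applies here too. By
\eqref{Wform}, $(a|b)_{p,t}\to(a|\infty)_{p,t}$ as $b\to\infty$, uniformly on
$\Delta$. In particular, (H1) remains valid with this index.

The next lemma says that the path passes near each point of a geodesic joining
two of its points, at an index which does not depend on $t$.

\begin{lemma}\label{l:shadow}
Let $a\leq b<\infty$ and $0\leq\theta\leq1$. There is an index $i\in[a,b]$ with
\[
\big\langle\dist(\xi_{t}(a,b,\theta),o_{t}(i))\big\rangle\leq C(\deg(a,b)+1).
\]
\end{lemma}

\begin{proof}
Put $m=\deg(a,b)$. If $m=0$, the points $o_{t}(i)$ lie along the geodesic at
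unit spacing, and the claim is clear.

Otherwise let $j$ be the least index with $\deg(a,j)>m/2$, so that
$\deg(a,j-1)$ and $\deg(j,b)$ are at most $m/2$. Since
$(j|b)_{a}+(j|a)_{b}=d(a,b)$, either $\theta d(a,b)\leq(j|b)_{a}$ or
$(1-\theta)d(a,b)\leq(j|a)_{b}$.

In the first case choose $\theta'\in[0,1]$ with
$\theta'd(a,j)=\theta d(a,b)$, and put
$u_{t}=\min\{\theta d(a,b),(j|b)_{a,t}\}$. By Lemma \ref{l:cartan}(i), both
$|\theta d_{t}(a,b)-u_{t}|$ and $|\theta'd_{t}(a,j)-u_{t}|$ have mean at most
$Cm$. By (H2), the mean distance from $\xi_{t}(a,b,\theta)$ to
$\xi_{t}(a,j,\theta')$ is at most $Cm$, and by (H3) the latter point is within
$1$ of $\xi_{t}(a,j-1,\theta')$. In the second case we similarly reach a point
$\xi_{t}(j,b,\theta')$. In either case the degree has been halved at a cost of
at most $Cm$, and the lemma follows on iterating.
\end{proof}

We measure progress along the path by $\lambda(i)=d(0,i)$, which changes by at
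most $1$ at each step and tends to infinity. For a real number $x\geq0$, which
we call a \emph{level}, define
\[
\sigma(x)=\max\{i:\lambda(i)\leq x\}.
\]
Put $\sigma(x)=0$ for $x<0$ and $\sigma(\infty)=\infty$. Note that
$\lambda(i)>x-1$ for all $i\geq\sigma(x)$. Once a base index $p$ is fixed, we
write $(a|b)_{t}$ for $(a|b)_{p,t}$ and put
\[
\df_{t}(a)=d(p,a)-d_{t}(p,a).
\]

\begin{lemma}\label{l:link}
Let $x,s>0$ and $p=\sigma(x)$. Suppose that either
\begin{itemize}
\item[(i)] $\sigma(x+s)\leq a\leq b\leq\infty$ and $m=\deg(p,b)$, or
\item[(ii)] $a\leq b\leq p$, $\max\{\lambda(a),\lambda(b)\}\leq x-s$ and
$m=\deg(a,p)$.
\end{itemize}
Then, for all $t\in\Delta$,
\[
(a|b)_{t}\geq s-C(m+1)-\tfrac12\big(\df_{t}(a)+\df_{t}(b)\big).
\]
\end{lemma}

\begin{proof}
Since $d_{t}(a,b)\leq d(a,b)+Cm$, it is enough to show that
$(a|b)_{p}\geq s-C(m+1)$, and we may assume that $b$ is finite. Choose
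$\theta\in[0,1]$ with $\theta d(a,b)=(p|b)_{a}$, and write
$\xi_{t}=\xi_{t}(a,b,\theta)$. By (H2), the point of $[o_{t}(a),o_{t}(b)]$ at
distance $(p|b)_{a,t}$ from $o_{t}(a)$ is within $(a|b)_{t}+\delta$ of
$o_{t}(p)$. Hence, by Lemma \ref{l:cartan}(i),
\begin{equation}\label{near}
\langle\dist(o_{t}(p),\xi_{t})\rangle\leq(a|b)_{p}+C(m+1).
\end{equation}

In case (i), the index $i$ given by Lemma \ref{l:shadow} satisfies
$d(p,i)\geq\lambda(i)-\lambda(p)\geq s-1$. So the left side of \eqref{near} is
at least $s-C(m+1)$.

In case (ii), (H3) gives
\[
\langle\dist(o_{t}(0),\xi_{t})\rangle
\leq(1-\theta)\lambda(a)+\theta\lambda(b)\leq x-s.
\]
Since $\lambda(p)>x-1$, the left side of \eqref{near} is at least $s-1$.
\end{proof}

\begin{lemma}\label{l:chain}
Suppose that $(b_{j}|b_{j+1})_{t}\geq g_{j}$ for $0\leq j\leq J$, where
$g_{j+1}\geq g_{j}+\delta$. Then $(b_{0}|b_{J+1})_{t}\geq g_{0}-\delta$.
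\end{lemma}

\begin{proof}
By (H1) and downward induction, $(b_{j}|b_{J+1})_{t}\geq g_{j}-\delta$ for each
$j\leq J$.
\end{proof}

\section{Existence of convergents without spurious poles for functions with
good rational approximations}\label{S:main}

We can now show that one good rational approximation, wherever its poles may
lie, forces some convergent to be uniformly good.

\begin{proposition}\label{prop1}
Let $K\subset U$ be compact and let $\kappa>1$. There are $c>0$ and $n_{0}$,
depending only on $U$, $K$ and $\kappa$, with the following property. Let $f$ be
holomorphic in $U$, with $|f|\leq1$ and $f(\infty)=0$. Let $n\geq n_{0}$, and
suppose that there are polynomials $P^{*}$, $Q^{*}$ with $\deg Q^{*}\leq n$,
$\|Q^{*}\|\geq1$ and
\begin{equation}\label{hyp}
|Q^{*}f-P^{*}|\leq(\log n)^{-\kappa n}\quad\text{on }U\cap\Delta.
\end{equation}
Then $f$ has a convergent with $\deg Q_{k}\leq n$ and
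\[
\left|f-\frac{P_{k}}{Q_{k}}\right|\leq(\log n)^{-cn}\quad\text{on }K.
\]
\end{proposition}

The proof occupies this section. From now on the positive constants $C$ and $c$
may depend on $U$, $K$ and $\kappa$. We assume that $n$ is large, and $o(1)$
refers to $n\to\infty$, uniformly in everything else. Put
\[
L=\frac{\kappa}{2}\log\log n,\qquad X=Ln,
\]
so that $\log n=e^{2L/\kappa}$ and the right side of \eqref{hyp} is $e^{-2X}$.
Fix $\gamma\in(0,1/8]$ with
\begin{equation}\label{gamma}
1-4\gamma>1/\kappa,
\end{equation}
and define the scales $s_{j}=(1+\gamma)^{j}\sqrt{L}$ for $j\geq0$. At most
$C\log n$ of them are less than $2X$, and Lemma \ref{l:chain} applies with
$g_{j}=\gamma s_{j}$.

Let $\tau(x)=\deg(0,\sigma(x))$. This is a non-decreasing function on
$\mathbb{R}$ with values in $[0,n]$. Given a constant $B\geq2$, we call a level
$x\in[\gamma X/8,(1-\gamma/8)X]$ \emph{regular} if
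{\allowdisplaybreaks
\begin{align}
\tau(x+s)-\tau(x)&\leq(1+\gamma)s/L&&\text{for all }s>0,\label{R1}\\
\tau(x)-\tau(x-s)&\leq Bs/L&&\text{for all }s>0,\label{R2}\\
\tau(x)-\tau(x-s_{j})&\leq(1+\gamma)^{2}s_{j}/L
&&\text{for all but at most $B$ values of $j$}.\label{R3}
\end{align}
}

\begin{lemma}\label{l:reg}
If $B$ is large enough in terms of $\gamma$, then the regular levels form a set
of measure at least $\gamma X/8$.
\end{lemma}

\begin{proof}
Let $\mathcal{F}$ be the set of all real $x$ satisfying \eqref{R1}. By Riesz's
rising sun lemma, $\mathbb{R}\setminus\mathcal{F}$ has measure at most
$X/(1+\gamma)\leq(1-\gamma/2)X$. Hence $\mathcal{F}$ meets
$[\gamma X/8,(1-\gamma/8)X]$ in measure at least $\gamma X/4$. By the same
lemma, \eqref{R2} fails on a set of measure at most $X/B$.

Suppose that $x\in\mathcal{F}$ and that the inequality in \eqref{R3} fails for
some $j$. Then $[x-s_{j+1},x-s_{j}]$ contains no point of $\mathcal{F}$. It
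therefore lies in a component $I$ of $\mathbb{R}\setminus\mathcal{F}$, with
$|I|\geq\gamma s_{j}$ and $x\in[\sup I,\sup I+s_{j}]$. So the integral over
$\mathcal{F}$ of the number of such $j$ is at most
\[
\sum_{I}\ \sum_{s_{j}\leq|I|/\gamma}s_{j}
\leq\sum_{I}\frac{2|I|}{\gamma^{2}}\leq\frac{2X}{\gamma^{2}}.
\]
Thus \eqref{R3} fails on a subset of $\mathcal{F}$ of measure at most
$2X/(\gamma^{2}B)$.
\end{proof}

We fix such a $B$. Let $x$ be regular, take $p=\sigma(x)$ as base index, and put
$a_{0}=\sigma(x-s_{0})$ and $b_{0}=\sigma(x+s_{0})$. By \eqref{R1} and
\eqref{R2}, $\deg(a_{0},b_{0})\leq2B/\sqrt{L}<1$. So every letter between
$a_{0}$ and $b_{0}$ is $D$, and $(a_{0}|b_{0})_{t}=0$. Applying (H1) twice, we
find that, for any index $b$,
\begin{equation}\label{straight}
\min\{(a_{0}|0)_{t},\,(b_{0}|b)_{t}\}\geq\gamma s_{0}-\delta
\quad\Longrightarrow\quad(0|b)_{t}\leq2\delta.
\end{equation}
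We first show that this happens outside a set of small area.

\begin{lemma}\label{l:area}
Let $x$ be regular, $p=\sigma(x)$ and $x\leq y\leq\infty$. Then
\[
\nu\{t\in\Delta:(0|\sigma(y))_{t}>2\delta\}\leq e^{-cL}.
\]
\end{lemma}

\begin{proof}
If $y<x+s_{0}$, then $o_{t}(\sigma(y))$ lies on the geodesic
$[o_{t}(p),o_{t}(b_{0})]$, so that $(0|\sigma(y))_{t}\leq(0|b_{0})_{t}$. We may
therefore assume that $y\geq x+s_{0}$.

Define $J$ by $s_{J}\leq\min\{y-x,X\}<s_{J+1}$. Put $b_{j}=\sigma(x+s_{j})$ for
$j\leq J$, and $b_{J+1}=\sigma(y)$. By \eqref{R1}, and because all degrees are
at most $n=X/L$,
\[
\deg(p,b_{j})\leq(1+\gamma)s_{j}/L,\qquad0\leq j\leq J+1.
\]
By Lemma \ref{l:cartan}(ii) with $\alpha=2$, each of the inequalities
\begin{equation}\label{def1}
\df_{t}(b_{j})\leq(1-2\gamma)s_{j}
\end{equation}
holds outside a set of measure $Ce^{-2(1-4\gamma)L}$. Where they all hold, Lemma
\ref{l:link}(i) gives
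\[
(b_{j}|b_{j+1})_{t}\geq s_{j}\big(1-o(1)-(1-2\gamma)(1+\gamma/2)\big)
\geq\gamma s_{j},
\]
and Lemma \ref{l:chain} gives $(b_{0}|\sigma(y))_{t}\geq\gamma s_{0}-\delta$.

Now put $a_{j}=\sigma(x-s_{j})$, stopping at the first $j$ with $s_{j}>x$, for
which $a_{j}=0$. By \eqref{R3}, the analogue of \eqref{def1} for $a_{j}$ again
holds outside a set of measure $Ce^{-2(1-4\gamma)L}$, except for at most $B$
values of $j$. For these values, \eqref{R2} gives the bound $Ce^{-L/B}$ instead.
Where all these inequalities hold, \eqref{R2} and Lemmas \ref{l:link}(ii) and
\ref{l:chain} give $(a_{0}|0)_{t}\geq\gamma s_{0}-\delta$.

By \eqref{straight}, the set in the statement has measure at most
\[
Ce^{2L/\kappa}e^{-2(1-4\gamma)L}+CBe^{-L/B},
\]
and the lemma follows from \eqref{gamma}.
\end{proof}

We next bring in the fact that $f$ is holomorphic. Fix $\rho\in(0,1/8]$ such
that $\dist(t,U^{c})>3\rho$ for all finite $t\in K$, and put
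\[
E=\{t:2\rho\leq\dist(t,U^{c})\leq3\rho\}.
\]
Fix a smooth function $\varphi\geq0$ which equals $1$ on the $\rho$-neighborhood
of $E$ and whose support $E'$ is a compact subset of $U\cap\{|t|<1\}$. Put
\[
\mathbf{w}_{p}=W(0,p)^{-1}\begin{pmatrix}1\\f\end{pmatrix}.
\]

\begin{lemma}\label{l:w}
There is a set $Z_{0}$ with $h_{1}(Z_{0})\leq e^{-cL}$ such that, if $x$ is
regular, $p=\sigma(x)$ and $t\in E'\setminus Z_{0}$, then
\[
\left|\mathbf{w}_{p}-\frac{\mathbf{v}_{p}}{Q_{\ell}}\right|
\leq o(1)\left|\frac{\mathbf{v}_{p}}{Q_{\ell}}\right|,
\qquad
\|W(0,p)\|\,|\mathbf{w}_{p}|\leq Ce^{2(0|\infty)_{t}}.
\]
\end{lemma}

\begin{proof}
Write $W=W(0,p)$ and $r=P_{\ell}/Q_{\ell}$. Apply Lemma \ref{l:np}, and then
apply Lemma \ref{l:cartan} to $\log|Q^{*}|$ and $\log|Q_{\ell}|$. This gives
$|f-r|\leq e^{-2X+\gamma X/8}$ on $E'$, outside a set $Z_{0}$ of the stated
size. By Lemma \ref{l:cartan}(i),
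$\|W\|^{2}\leq e^{2x+Cn}\leq e^{2X-\gamma X/4+Cn}$, so that
$\|W\|^{2}|f-r|=o(1)$.

Since $\|W^{-1}\|=\|W\|$, we have
$|\mathbf{w}_{p}-\mathbf{v}_{p}/Q_{\ell}|\leq\|W\|\,|f-r|$, while
$|\mathbf{v}_{p}/Q_{\ell}|\geq1/\|W\|$. This proves the first inequality. The
second follows from it, because
\[
e^{2(0|\infty)_{t}}=\frac{\|W\|\,|\mathbf{v}_{p}/Q_{\ell}|}{\sqrt{1+|r|^{2}}}
\]
and $|r|\leq2$.
\end{proof}

Let $\eta=e^{-cL}$, with $c$ small enough for both Lemma \ref{l:area} and Lemma
\ref{l:w}. For finite levels $x$ and $y$, define
{\allowdisplaybreaks
\begin{align*}
\Phi(x)&=\frac{1}{2\pi}\int d_{t}(0,\sigma(x))\,\nabla^{2}\varphi\,dA,\\
\Phi(x,y)&=\frac{1}{2\pi}\int d_{t}(\sigma(x),\sigma(y))\,\nabla^{2}\varphi\,dA,
\end{align*}
}
where $dA$ denotes area. These are the integrals of $\varphi$ against the
corresponding Riesz measures, and so are non-negative. The next lemma shows that
they are small and almost additive.

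\begin{lemma}\label{l:mass}
If $x\leq y$ are regular, then $\Phi(x)\leq C\eta X$ and
\[
|\Phi(x,y)-\Phi(y)+\Phi(x)|\leq C(1+\eta(y-x)).
\]
\end{lemma}

\begin{proof}
Let $p=\sigma(x)$ and $g(t)=d_{t}(0,p)+\log|\mathbf{w}_{p}(t)|$. On $E'$ we have
\[
0\leq g\leq2d_{t}(0,p)+1\leq CX.
\]
By Lemmas \ref{l:area} and \ref{l:w}, $g\leq C$ on $E'$ outside a set of measure
$2\eta$. Since $\log|\mathbf{w}_{p}|$ is subharmonic near $E'$,
\[
\Phi(x)\leq\frac{1}{2\pi}\int g\,\nabla^{2}\varphi\,dA
\leq C(1+\eta X)\leq C\eta X.
\]

Next let $b=\sigma(y)$, so that
\begin{equation}\label{add}
d_{t}(p,b)=d_{t}(0,b)-d_{t}(0,p)+2(0|b)_{t}.
\end{equation}
Taking means gives $d(p,b)\leq y-x+1+2(0|b)_{p}$. By \eqref{R1} and Lemma
\ref{l:cartan}(i),
\[
0\leq(0|b)_{t}\leq d_{t}(p,b)\leq d(p,b)+C(y-x)/L
\]
on $\Delta$. Lemma \ref{l:area} now shows that
\[
(0|b)_{p}\leq2\delta+\eta\big(2(y-x)+1+2(0|b)_{p}\big),
\]
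whence $(0|b)_{p}\leq C(1+\eta(y-x))$. It remains to integrate \eqref{add}
against $\nabla^{2}\varphi$.
\end{proof}

We can now choose the level at which to cut the continued fraction. Put
$\beta=\gamma/100$.

\begin{lemma}\label{l:choice}
There is a regular level $x$ with the following properties.
\begin{itemize}
\item[(i)] For $0<s\leq X$, each of the intervals $[x-s,x-\beta s]$ and
$[x+\beta s,x+s]$ contains a regular level.
\item[(ii)] If $y$ is regular and $|y-x|\geq\eta^{-1/2}$, then
$\Phi(x,y)\leq\eta^{1/4}|y-x|$.
\end{itemize}
\end{lemma}

\begin{proof}
We use the fact that a finite family of intervals has a subfamily with the same
union which splits into two families of disjoint intervals. The measure of an
arbitrary union of non-degenerate intervals is approximated by that of finite
subunions.

If (i) fails at $x$, then $x$ is an endpoint of a closed interval in $[-X,2X]$
in which the regular levels have proportion at most $\beta$. The regular levels
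at which (i) fails therefore have measure at most $6\beta X$.

If (ii) fails at a regular $x$, then $x$ is an endpoint of an interval $[x',y']$
with regular endpoints, with length at least $\eta^{-1/2}$, and with
$\Phi(x',y')>\eta^{1/4}(y'-x')$. Take finitely many disjoint intervals of this
kind, of total length $\Lambda$. There are at most $\eta^{1/2}\Lambda$ of them.
Apply Lemma \ref{l:mass} to these intervals and to the gaps between them, and
add. The values of $\Phi(\cdot)$ telescope and the gaps contribute non-negative
terms, so
\[
\eta^{1/4}\Lambda\leq C\eta X+C\eta^{1/2}\Lambda.
\]
Hence $\Lambda\leq C\eta^{3/4}X$, and the regular levels at which (ii) fails
have measure $o(X)$.

Since $6\beta<\gamma/8$, the lemma follows from Lemma \ref{l:reg}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop1}]
Let $x$ be as in Lemma \ref{l:choice}, and let $p=\sigma(x)$. We repeat the
argument of Lemma \ref{l:area}, this time estimating $h_{1}$.

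Let $J$ be the largest integer with $s_{0}\beta^{-J}\leq X$. Put $u_{0}=s_{0}$
and $u_{J+1}=X$. For $1\leq j\leq J$, choose
$u_{j}\in[s_{0}\beta^{1-j},s_{0}\beta^{-j}]$ such that $x+u_{j}$ is regular.
Put $b_{j}=\sigma(x+u_{j})$ for $j\leq J$, and $b_{J+1}=\infty$. Then
\[
s_{j}/2\leq u_{j}\leq u_{j+1}\leq\beta^{-2}u_{j}\quad(j\leq J),\qquad
\deg(p,b_{j})\leq Bu_{j}/L\quad(j\leq J+1).
\]

Claim: For all $t\in E$ outside a set with $h_{1}=o(1)$,
\begin{equation}\label{def2}
\df_{t}(b_{j})\leq\beta^{2}u_{j}/4,\qquad0\leq j\leq J+1.
\end{equation}

Proof of Claim: There are $O(L)$ values of $j$ for which $u_{j}<\eta^{-1/2}$ or
$j=J+1$, and they include $j=0$. For each of them, Lemma \ref{l:cartan}(ii)
shows that \eqref{def2} fails on a set with $h_{1}\leq Ce^{-\beta^{2}L/(4B)}$.
For each other $j$, Lemma \ref{l:choice}(ii) allows us to apply Lemma
\ref{l:cartan}(iii) with $m'=\eta^{1/4}u_{j}$ and $y=\eta^{-1/8}$. This gives
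\[
\df_{t}(b_{j})\leq Cu_{j}/L+\eta^{1/8}u_{j}=o(u_{j})
\]
on $E$, outside a set with $h_{1}\leq C\exp(-\eta^{-1/8})$. There are at most
$Ce^{2L/\kappa}$ such $j$, and the claim follows.

Where \eqref{def2} holds, Lemma \ref{l:link}(i) gives
\[
(b_{j}|b_{j+1})_{t}\geq u_{j}-o(u_{j})-u_{j}/4\geq\gamma s_{j},
\]
and so, by Lemma \ref{l:chain}, $(b_{0}|\infty)_{t}\geq\gamma s_{0}-\delta$. The
same argument applies to the left of $x$, using regular levels $x-u_{j}$, the
last index $a_{J+1}=0$, and Lemma \ref{l:link}(ii). It gives
$(a_{0}|0)_{t}\geq\gamma s_{0}-\delta$. Also $\lambda(p)>\gamma X/8-1$, so Lemma
\ref{l:cartan}(ii) gives $d_{t}(0,p)\geq\gamma X/10$ outside a set with
$h_{1}=o(1)$.

Write $W=W(0,p)$. Combining these facts with \eqref{straight} and Lemma
\ref{l:w}, we obtain a set $Z\supset Z_{0}$ with $h_{1}(Z)=o(1)$ such that, on
$E\setminus Z$,
\begin{equation}\label{three}
(b_{0}|\infty)_{t}\geq\gamma s_{0}-\delta,\qquad
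\|W\|\,|\mathbf{w}_{p}|\leq C,\qquad\|W\|\geq e^{\gamma X/10}.
\end{equation}

Let $v_{2}$ and $w_{2}$ be the second coordinates of $\mathbf{v}_{p}$ and
$\mathbf{w}_{p}$. With $h=b_{0}-p$ we have
$\mathbf{v}_{b_{0}}=D^{-h}\mathbf{v}_{p}$, so that
\[
2(b_{0}|\infty)_{t}=h+\log|\mathbf{v}_{p}|-\log|\mathbf{v}_{b_{0}}|
\leq\log\frac{|\mathbf{v}_{p}|}{|v_{2}|}.
\]
Hence $|v_{2}|\leq o(1)|\mathbf{v}_{p}|$ on $E\setminus Z$ and, by Lemma
\ref{l:w}, $|w_{2}|\leq o(1)|\mathbf{w}_{p}|$ there. Now write $W$ in the form
\eqref{Wform}. Then $\mathbf{w}_{p}=\pm(-e^{-s}R_{k-1},\,e^{s}R_{k})$, and
\eqref{three} gives, on $E\setminus Z$,
\[
|Q_{k-1}R_{k}|\leq\|W\|\,|w_{2}|=o(1),\qquad
|R_{k-1}R_{k}|\leq|\mathbf{w}_{p}|^{2}\leq Ce^{-\gamma X/5}.
\]

The image of $Z$ under $t\mapsto\dist(t,U^{c})$ has outer measure at most
$2h_{1}(Z)<\rho$. So there is an $r\in[2\rho,3\rho]$ such that the set
$\{\dist(t,U^{c})=r\}$ lies in $E\setminus Z$. By \eqref{det}, the functions
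$Q_{k-1}R_{k}$ and $R_{k-1}R_{k}$ are holomorphic in $U$, including at $\infty$.
By the maximum principle, the bounds $o(1)$ and $Ce^{-\gamma X/5}$ persist where
$\dist(t,U^{c})\geq r$, and in particular on $K$. By \eqref{det} again,
$|Q_{k}R_{k-1}|\geq1/2$ on $K$, and therefore
\[
\left|f-\frac{P_{k}}{Q_{k}}\right|
=\frac{|R_{k-1}R_{k}|}{|Q_{k}R_{k-1}|}\leq Ce^{-\gamma X/5}\leq(\log n)^{-cn}.
\qedhere
\]
\end{proof}

\section{The Meromorphic Case}\label{S:mero}
To apply Proposition \ref{prop1} we need good rational approximations. For a
function holomorphic in a disc of large radius $R$, the Taylor polynomial of
degree $n$ has error about $R^{-n}$. We need the fact that, for some $n$,
rational functions achieve about $R^{-2n}$. This phenomenon was established by
Parfenov \cite{P88} using singular numbers, and the next lemma is an elementary
quantitative version of that idea.

\begin{lemma}\label{l:hankel}
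Let $0<\epsilon<1$, $\varrho>1$ and $N\geq1$. Let $G$ be holomorphic for
$|z|\leq2\varrho$, with $|G|\leq\varrho^{\epsilon N/2}$ there. Then there is a
monic polynomial $q$, of some degree $j<N$, such that the coefficients of the
negative powers of $t$ in $q(t)G(1/t)$ form a sequence of $\ell^{2}$-norm at
most
\[
\varrho^{-2(1-\epsilon)(j+\epsilon N/4)}.
\]
\end{lemma}

\begin{proof}
Let $G=\sum c_{i}z^{i}$ and $M=\varrho^{\epsilon N/2}$. The sequence belonging
to $q=t^{j}$ is $\mathbf{c}_{j}=(c_{i+j})_{i\geq1}$. The least norm attainable
with $q$ monic of degree $j$ is thus the distance $\omega_{j}$ from
$\mathbf{c}_{j}$ to the span of $\mathbf{c}_{0},\dots,\mathbf{c}_{j-1}$.

By Cauchy's estimate, $\varrho^{j}\mathbf{c}_{j}$ is the image of a vector of
norm at most $M$ under the diagonal operator with entries
$\varrho^{-1},\varrho^{-2},\dots$. The $N$-th exterior power of this operator
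has norm $\varrho^{-N(N+1)/2}$. Hence
\[
\prod_{j<N}\omega_{j}=|\mathbf{c}_{0}\wedge\dots\wedge\mathbf{c}_{N-1}|
\leq M^{N}\varrho^{-N^{2}}=\varrho^{-(1-\epsilon/2)N^{2}}.
\]
Since $\sum_{j<N}2(1-\epsilon)(j+\epsilon N/4)\leq(1-\epsilon/2)N^{2}$, some
$\omega_{j}$ satisfies the stated bound.
\end{proof}

\begin{theorem}\label{t1}
Let $F$ be meromorphic in $\mathbb{C}$ and holomorphic at $0$. Suppose that, for
some $\alpha<2$, there are arbitrarily large $R$ with
$T(R,F)\leq\exp(R^{\alpha})$. Then there is an infinite set $\mathcal{S}$ of
positive integers such that, for every compact set $K\subset\mathbb{C}$
containing no pole of $F$,
\begin{equation}\label{conv}
\lim_{m\to\infty,\ m\in\mathcal{S}}\ \max_{K}|F-\pi_{m}|^{1/m}=0.
\end{equation}
\end{theorem}

\begin{proof}
We may assume that $F$ is not rational, that $F(0)=0$ and that $\alpha>0$. Put
$f(t)=F(1/t)$.

We first show that, for some $\kappa>1$ and infinitely many $n$, there are
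polynomials $P^{*}$, $Q^{*}$, with $Q^{*}$ monic of degree at most $n$, such
that
\begin{equation}\label{goodapp}
|Q^{*}f-P^{*}|\leq(\log n)^{-\kappa n}\quad\text{for }|t|\geq2.
\end{equation}
Choose $\alpha'$ and $\epsilon>0$ with $\alpha<\alpha'<2(1-\epsilon)$. Take a
large $R$ as in the statement, and put $N=\lceil\exp(R^{\alpha'})\rceil$. Let
$z_{1},\dots,z_{k}$ be the poles of $F$ in $|z|\leq R/2$, with multiplicity, so
that $k\leq T(R,F)/\log2=o(N)$. Put $\Pi(z)=\prod(1-z/z_{i})$ and $G=\Pi F$. The
Poisson integral over $|z|=R/2$ gives
\[
\log\max_{|z|\leq R/4}|G|\leq3\,T(R,F)+O(k\log R)=o(N).
\]
So Lemma \ref{l:hankel} applies with $\varrho=R/8$. With $q$ and $j$ from that
lemma, put
\[
Q^{*}(t)=q(t)\,t^{k}\,\Pi(1/t),\qquad n=\lfloor j+\epsilon N/4\rfloor\geq j+k,
\]
and let $P^{*}$ be the polynomial part of $Q^{*}f=t^{k}q(t)G(1/t)$. For
$|t|\geq2$, the Cauchy--Schwarz inequality gives
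$|Q^{*}f-P^{*}|\leq(R/8)^{-2(1-\epsilon)n}$. Since $\log n\leq2R^{\alpha'}$,
this proves \eqref{goodapp} for any $\kappa$ with
$1<\kappa<2(1-\epsilon)/\alpha'$.

The hypothesis on $F$ is unchanged when $z$ is rescaled. Applying what we have
proved to $F(2rz)$, where $r\geq1$, we obtain \eqref{goodapp} for $|t|\geq1/r$,
with $\|Q^{*}\|\geq1$.

Rescale so that $F$ has no poles in $|z|\leq8$, and let $K$ be as in the
statement. Let $U^{c}$ consist of a small closed disc $|t|\leq1/r$, together
with small closed discs about the finitely many poles of $f$ in $|t|\geq1/r$. We
choose these discs to lie in $|t|\leq1/4$ and to miss the image of $K$. Then $f$
is bounded in $U$. After dividing $f$ by a constant and decreasing $\kappa$
slightly, we may apply Proposition \ref{prop1}. It gives infinitely many $n$,
and for each of them an $m\leq n$, with
\[
\max_{K}|F-\pi_{m}|\leq C(\log n)^{-cn}.
\]
If $K$ has non-empty interior, then $m\to\infty$ with $n$, because $F$ is not
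rational. Letting $K$ run through an exhaustion of the complement of the poles,
and choosing one sufficiently large $n$ for each $K$, we obtain $\mathcal{S}$.
\end{proof}

Remark: For entire $F$, the hypothesis holds if $|F(z)|\leq\exp\exp(R^{\alpha})$
on a sequence of circles $|z|=R\to\infty$, for some $\alpha<2$. Thus Theorem
\ref{t1} applies to $\Gamma(1+z)$ and $\zeta(z)$, and equally to the generating
function $\exp(e^{z}-1)$ of the Bell numbers.

\section{Other Domains and Arbitrary Power Series}\label{S:other}
Proposition \ref{prop1} makes no assumption on the shape of $U$, and this allows
us to treat quite general singularities. For $F$ holomorphic on a closed disc
about $0$, let $\rho_{n}(F)$ be the error of best uniform approximation to $F$
on that disc by rational functions of degree at most $n$.

\begin{theorem}\label{t2}
Suppose that $\rho_{n}(F)=O((\log n)^{-\kappa n})$ for some $\kappa>1$. Let
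$\Omega$ be any domain of the Riemann sphere which contains the disc and in
which $F$ is meromorphic. Then there is an infinite set $\mathcal{S}$ such that
\eqref{conv} holds for every compact $K\subset\Omega$ containing no pole of $F$.
\end{theorem}

\begin{proof}
We transfer the approximations from the disc to $\Omega$, in the manner of
Gonchar \cite{G72}. We may assume that $F$ is not rational, that $F(0)=0$, and
that the disc is $|z|\leq8$. Put $f(t)=F(1/t)$, and let $\Omega'$ be the image
of $\Omega$ in the $t$-sphere with the poles of $f$ removed. Given $K$, choose
an open set $U$ which contains $\{|t|\geq1/8\}$ and the image of $K$, and whose
closure lies in $\Omega'$.

Put $\epsilon_{n}=(\log n)^{-\kappa n}$. There are polynomials $p_{n}$, $q_{n}$
of degree at most $n$, with $\|q_{n}\|=1$, such that $g_{n}=q_{n}f-p_{n}$ is
$O(\epsilon_{n})$ for $1/8\leq|t|\leq1$. Then $\|p_{n}\|=O(1)$, so that
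$|g_{n}|\leq C^{n}$ on any fixed compact subset of $\Omega'\cap\mathbb{C}$.

Let $H\subset\Omega'\cap\Delta$ be a compact neighborhood of
$H_{0}=\overline{U}\cap\{|t|\leq1/8\}$. By the two-constants theorem there is an
$\omega>0$ such that $|g_{N}|\leq C^{N}\epsilon_{N}^{\omega}$ on $H$ for all
large $N$. Take $N=n\lceil1/\omega\rceil$, so that
$\epsilon_{N}^{\omega}\leq\epsilon_{n}$. The function $q_{N}g_{n}-q_{n}g_{N}$ is
a polynomial. It is $O(\epsilon_{n})$ on the unit circle, and hence on $\Delta$.
Therefore $|q_{N}g_{n}|\leq C^{n}\epsilon_{n}$ on $H$.

By Lemma \ref{l:cartan}, each point of $H_{0}$ is the center of a closed disc in
$H$ on whose boundary $|q_{N}|\geq C^{-n}$. The maximum principle now gives
$|g_{n}|\leq C^{n}\epsilon_{n}$ on $H_{0}$, and so on $U\cap\Delta$. After
decreasing $\kappa$ slightly, this is \eqref{hyp}, and we conclude as in the
proof of Theorem \ref{t1}.
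\end{proof}

For example, let $F$ be holomorphic on the sphere apart from finitely many
essential singularities, each of finite order and none at $0$. Truncating the
principal parts shows that $\rho_{n}(F)=O(n^{-cn})$, so Theorem \ref{t2} applies
with no restriction on the orders. It also applies to every series
\[
F(z)=\sum_{k=2}^{\infty}\frac{c_{k}}{z-z_{k}},\qquad
|z_{k}|\geq1,\quad|c_{k}|\leq(\log k)^{-\kappa k},\quad\kappa>1,
\]
where the $z_{k}$ may accumulate along a curve or on a set of positive area.

Finally, the constants in Proposition \ref{prop1} do not depend on $f$. This
gives a result with no hypothesis on the function at all.

\begin{theorem}\label{t3}
Let $F$ be holomorphic at $0$ and let $\theta>1/2$. There is a $c>0$ such that,
for every large $N$, some $m\leq N$ satisfies
\[
|F(z)-\pi_{m}(z)|\leq(\log N)^{-cN}\quad\text{for }|z|\leq(\log N)^{-\theta}.
\]
\end{theorem}

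\begin{proof}
We may assume that $F(0)=0$ and that $F$ is holomorphic, with $|F|\leq1$, for
$|z|\leq r$. Put $R=(\log N)^{\theta}$, and choose $\epsilon>0$ and $\kappa$
with $1<\kappa<2\theta(1-\epsilon)$. Apply Lemma \ref{l:hankel} to
$G(z)=F(8z/R)$, with $\varrho=rR/16$ and with $N'=\lfloor N/2\rfloor$ in place
of $N$. Put
\[
f(t)=F\left(\frac{1}{Rt}\right),\qquad Q^{*}(t)=q(8t),\qquad
n=\lfloor j+\epsilon N'/4\rfloor,
\]
and let $P^{*}$ be the polynomial part of $Q^{*}f$. For large $N$ we have
$\epsilon N/10\leq n\leq N$ and, for $|t|\geq1/4$,
\[
|Q^{*}f-P^{*}|\leq\varrho^{-2(1-\epsilon)n}\leq(\log n)^{-\kappa n}.
\]
Now apply Proposition \ref{prop1} with $U=\{|t|>1/4\}$ and $K=\{|t|\geq1\}$,
both sets including $\infty$.
\end{proof}

\section{Concluding Remarks}
Our results do not decide the conjecture for entire or meromorphic functions of
arbitrary growth, and we have not shown that the exponent $2$ in Theorem
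\ref{t1} is best possible.

The condition $\kappa>1$, which produces both this exponent and the exponent
$1/2$ in Theorem \ref{t3}, is used only in Lemma \ref{l:area}. There each of
about $\log n$ scales may remove a set of area about $(\log n)^{-\kappa}$. If
$\kappa<1$, our estimates allow these sets to cover the whole disc. Any
substantial extension would therefore seem to require information on how the
exceptional sets at different scales overlap.

The proof also gives no formula for the good indices. It would be interesting to
know how sparse the set $\mathcal{S}$ can be forced to be, for a function of
given growth.

\end{document}
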